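# At least $2^{(1/4-o(1))n^2}$ graphs are determined by their spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van Dam and Haemers conjectured that almost all of the $2^{(1/2-o(1))n^2}$ graphs on $n$ vertices are determined by their adjacency spectrum. The best known lower bound on the number of such graphs has been $e^{cn}$, due to Koval and Kwan. We prove the lower bound $2^{(1/4-o(1))n^2}$. In fact, almost every balanced bipartite graph becomes determined by its spectrum when a fixed graph on 17 vertices is attached to it by one edge.

## 1. Introduction

A graph is *determined by its spectrum* (DS) if every graph with the same adjacency eigenvalues is isomorphic to it. The central conjecture of the subject, due to van Dam and Haemers [1, 2], is that almost all graphs are DS.

**Previous results.** Van Dam and Haemers [1] found $e^{c\sqrt n}$ DS graphs on $n$ vertices. Koval and Kwan [3] improved this to $e^{cn}$, and explained why even $\exp(n^{1+\varepsilon})$ should require new methods. Their bound has remained the best known; see [7, 8].

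Much more is known when the spectrum of the complement is also given. For this *generalized spectrum*, Wang and Xu [4], Wang [5], and Wang, Wang and Zhu [6] gave arithmetic criteria for uniqueness. Xiang [7] recently proved that almost all graphs are determined by their generalized spectrum. In these works the second spectrum forces the two adjacency matrices to be conjugate by a *rational* orthogonal matrix. A single spectrum does not in general supply such a matrix.

**New results.** We show how to apply the arithmetic method to the ordinary spectrum.

**Theorem 1.** *The number of unlabelled connected DS graphs on $n$ vertices is at least*
$$2^{\,n^2/4-n\log_2 n-O(n)}.$$

Thus the logarithm of the number of DS graphs has order $n^2$. The conjecture predicts the constant $1/2$ in place of $1/4$, and it remains open.

Let $T_j$ consist of a triangle and a path $t_0t_1\dots t_j$ meeting the triangle only in $t_0$. For a vertex $v$ of a graph $G$, let $X_L(G,v)$ be obtained from disjoint copies of $G$ and $T_L$ by identifying $v$ with $t_L$.

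From now on, $B$ is a uniformly random matrix in $\{0,1\}^{m\times m}$, and $G$ is the bipartite graph with adjacency matrix
$$A=\begin{pmatrix}0&B\\ B^{\mathsf T}&0\end{pmatrix}.$$

**Theorem 2.** *Fix $L\ge15$. With probability $1-o(1)$, the graph $X_L(G,v)$ is DS for every vertex $v$ of $G$.*

*Proof of Theorem 1 from Theorem 2.* Write $n=2m+L+2$ with $L\in\{15,16\}$, and let $v$ correspond to the last row of $B$. For $(1-o(1))2^{m^2}$ matrices $B$, the graph $X_L(G,v)$ is connected and DS. It has a unique triangle, so it determines the rooted graph $(G,v)$. Each connected rooted graph arises from at most $m!^2$ matrices. ∎

Write $\phi_F$ for the characteristic polynomial of a graph $F$. Theorem 2 follows immediately from the next two results.

**Proposition 3.** *Fix $L\ge 15$. With probability $1-o(1)$ the following holds for every $v$. Each graph cospectral with $X_L(G,v)$ has the form $X_L(G',v')$, where $\phi_{G'}=\phi_G$ and $\phi_{G'-v'}=\phi_{G-v}$.*

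**Theorem 4.** *With probability $1-\exp(-\Omega(m^{1/10}))$ the following holds for every $v$. Each rooted graph $(G',v')$ with $\phi_{G'}=\phi_G$ and $\phi_{G'-v'}=\phi_{G-v}$ is isomorphic to $(G,v)$.*

The idea of Proposition 3 is that a bipartite graph uses only half the coefficients of its characteristic polynomial. A pendant triangle lets us store a second polynomial in the other half, and its presence can be certified by counting odd closed walks.

Theorem 4 is a rooted bipartite analogue of Xiang's theorem, which we do not use. Its proof draws on the following earlier ideas:

- rational orthogonal matrices and invariant subspaces modulo primes [4, 5, 6], and the module viewpoint of [8];
- inverse Littlewood–Offord theory [9] and Fourier moment calculations [10];
- testing a short list of large primes against a fresh row [11]. The use of the discriminant and of isotropic lines in Section 4 parallels [7].

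Apart from textbook facts, the only external input is the theorem of Kahn, Komlós and Szemerédi [12] that a uniformly random $j\times j$ zero-one matrix is singular with probability $e^{-\Omega(j)}$. (They state the equivalent result for sign matrices of order $j+1$.) Throughout, $m$ is sufficiently large.

## 2. Proof of Proposition 3

With probability $1-o(1)$, the graph $G$ is connected and
$$\|B-\tfrac12J\|_{\rm op}=o(m),\qquad \sum_{u\in V(G)}(\deg_G u-m/2)^2=(\tfrac12+o(1))m^2, \tag{1}$$
where $J$ is the all-ones matrix. The first estimate follows from $\mathbb E\operatorname{tr}(MM^{\mathsf T})^2=O(m^3)$ for $M=B-J/2$. The second is Chebyshev's inequality, applied to each side. We use no other properties of $G$.

Let $X=X_L(G,v)$ have $n=2m+L+2$ vertices, degrees $d_u$, average degree $\bar d$, and largest eigenvalues $\lambda>\lambda_2$. By (1) and Weyl's inequalities, both $\lambda$ and $\bar d$ are $(\frac12+o(1))m$, and $\lambda_2=o(m)$. In particular $n=(4+o(1))\lambda$. Let $H$ be any graph cospectral with $X$.

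### Step 1: an edge count

Put $\Delta=n(\lambda-\bar d)=\mathbf 1^{\mathsf T}(\lambda I-A_X)\mathbf 1$. The nonzero eigenvalues of $\lambda I-A_X$ are at least $\lambda-\lambda_2$, so
$$(\lambda-\lambda_2)\Delta\le\|(\lambda I-A_X)\mathbf 1\|_2^2=\sum_u(d_u-\bar d)^2+(\lambda-\bar d)\Delta .$$
The $L+2$ added vertices have bounded degree, so (1) gives
$$\sum_u(d_u-\bar d)^2\le\sum_u(d_u-m/2)^2=(L+4+o(1))\lambda^2.$$
Hence $\Delta\le(L+4+o(1))\lambda$.

For $S\subseteq V(H)$, let $i(S)$ be the number of edges meeting $S$. The average degree of $H-S$ is at most $\lambda$, so $n\bar d-2i(S)\le\lambda(n-|S|)$. Therefore
$$|S|\le L+4+2i(S)/\lambda+o(1). \tag{2}$$

We also use the following standard fact.

$(*)$ *If $C$ is a shortest odd cycle in a triangle-free graph $F$, then at most $2|V(F)|$ edges of $F$ meet $C$.*

Indeed, $C$ has no chords. If an outside vertex had three neighbours on $C$, one of the three arcs between them would be odd. By minimality that arc has length at least $|C|-2$. The other two arcs would then be single edges, giving a triangle.

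### Step 2: the triangle lies in a large component

Since $\operatorname{tr}A_H^3=6$, the graph $H$ has exactly one triangle. Let $H_0$ be the component of $H$ with eigenvalue $\lambda$. It has a vertex of degree at least $\lambda$. It is not bipartite, because $-\lambda$ is not an eigenvalue of the connected non-bipartite graph $X$.

Every odd closed walk in $X$ of length at most $2L+3$ stays in $T_L$. Thus $D=\operatorname{tr}A_H^{2L+3}$ depends only on $L$. Call a vertex of $H$ *light* if its degree is at most $D$. By (2), there is no set of $L+5$ light vertices.

Any vertex $u$ on an odd closed walk of length at most $2L+1$ is light. Indeed, $u$ then lies on a closed walk of length exactly $2L+1$, so $(A_H^{2L+3})_{uu}\ge\deg_H u$. In particular, the vertices of the triangle are light.

Suppose the triangle is not in $H_0$. Let $C$ be a shortest odd cycle of $H_0$, of length $g\ge5$. Apply (2) and $(*)$ to the union of $C$ and the triangle. This gives $g+3\le L+20$. Since $L\ge15$ and $g$ is odd, we get $g\le2L+1$.

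All vertices within distance $(2L+1-g)/2$ of $C$ are therefore light. They do not exhaust $H_0$, so there are at least
$$g+(2L+1-g)/2\ge L+3$$
of them. With the triangle we have $L+6$ light vertices, a contradiction. So the triangle lies in $H_0$.

### Step 3: recovering the path

We prove by induction on $j=0,\dots,L$ that $H$ contains a copy of $T_j$ such that:

- the triangle is the only odd cycle of $H$ of length at most $2j+3$;
- if $j\ge1$, every edge of $H$ meeting $V(T_j)\setminus\{t_j\}$ belongs to $T_j$.

The case $j=0$ is known. Assume the statement for some $j<L$, and put $k=2j+5$. Let $c$ be the number of $k$-cycles in $H$, and let $b$ be the number of edges leaving $V(T_j)$. We claim that
$$\operatorname{tr}A_H^k=\operatorname{tr}A_{T_j}^k+2k(b+c). \tag{3}$$

Consider a closed $k$-walk that does not stay in $T_j$. The edges it uses an odd number of times contain an odd cycle. If this cycle has length $k$, the walk is one of its $2k$ traversals.

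Otherwise the cycle is the triangle. The walk then uses the three triangle edges, crosses each of the $j$ path edges at least twice, and uses at least two further steps to leave and re-enter $T_j$. These are all its $k$ steps. By parity of degrees, it leaves and returns along the same edge. Each of the $b$ leaving edges gives exactly $2k$ such walks. This proves (3).

The same formula holds for $X$, with $b=1$ and $c=0$. Hence $b+c=1$ in $H$. Step 2 gives $b\ge1$, so $b=1$ and $c=0$. This completes the induction.

Thus $H=X_L(G',v')$, where $G'$ has $2m$ vertices and no odd cycle of length at most $2L+3$. Suppose $G'$ has a shortest odd cycle, of length $g$. Applying (2) and $(*)$ to this cycle together with the $L+2$ added vertices gives $g\le18$, a contradiction. So $G'$ is bipartite.

### Step 4: separating the two polynomials

Put $P=\phi_{T_{L-1}}$ and $R=\phi_{T_{L-2}}$. Expansion along the bridge $t_{L-1}v$ gives
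$$\phi_X=P\phi_G-R\phi_{G-v},$$
and likewise for $H$. So $P\alpha=R\beta$, where $\alpha=\phi_G-\phi_{G'}$ and $\beta=\phi_{G-v}-\phi_{G'-v'}$.

By bipartiteness, $\alpha$ is an even polynomial and $\beta$ is odd. Unless both vanish, $R/P=\alpha/\beta$ is an odd function. However,
$$\frac{R(x)}{P(x)}=\sum_{k\ge0}w_kx^{-k-1},$$
where $w_k$ counts closed $k$-walks at $t_{L-1}$ in $T_{L-1}$. Since $w_{2L+1}>0$, this function is not odd. Hence $\alpha=\beta=0$. ∎

## 3. Eigenvectors with entries in an abelian group

The rest of the paper proves Theorem 4. Set
$$r=\lfloor m^{1/10}\rfloor,\qquad K=2^{r/3},\qquad \mathbb T=\mathbb R/\mathbb Z.$$
For $t\in\mathbb T$, let $\|t\|$ be its distance to $0$. For a vector or matrix $\xi$ over $\mathbb T$, let $\|\xi\|^2$ be the sum of $\|t\|^2$ over its entries $t$. Call $\xi\in\mathbb T^\ell$ *wide* if $\|\xi_j\|\ge1/4$ for at least $\ell/10$ indices $j$. In that case $\|\xi\|^2\ge\ell/160$.

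Let $\Gamma$ be an abelian group and $z\in\Gamma^\ell$. Write $\langle z\rangle$ for the subgroup generated by the entries of $z$, and put
$$\rho(z)=\max_{a\in\Gamma}\Pr\Big(\sum_j\epsilon_jz_j=a\Big),$$
where the $\epsilon_j$ are independent uniform bits. Call $z$ *spread* if $\langle z\rangle$ is finite and $(\chi(z_j))_j$ is wide for every nonzero homomorphism $\chi:\langle z\rangle\to\mathbb T$. For spread $z$, Fourier inversion gives
$$\rho(z)\le|\langle z\rangle|^{-1}+2^{-\ell/20}. \tag{4}$$

**Lemma 5.** *Let $m/5\le\ell\le m$, and let $\Sigma\subseteq\Gamma$ have at most $\exp(m^{1/4})$ elements. Let $\mathcal Z_\ell$ be the set of $z\in\Gamma^\ell$ all of whose subset sums lie in $\Sigma$. We can assign to each $z\in\mathcal Z_\ell$ a set $I(z)$ of at most $\sqrt m$ indices so that $\rho_*(z):=\rho(z|_{I(z)})$ satisfies*
$$\sum_{z\in\mathcal Z_\ell}\rho_*(z)^\ell\le e^{o(m)},\qquad \sum_{z\in\mathcal Z_\ell\text{ not spread}}\rho_*(z)^\ell\le e^{-\Omega(m)},$$
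*uniformly in $\Gamma$ and $\Sigma$.*

*Proof.* Put $\delta=m^{-1/5}$. For a set $I$ of indices, let $\mu_I$ be the law of $\sum_{j\in I}\epsilon_jz_j$. Let $\nu_I$ be the law of the difference of two independent samples from $\mu_I$. Define
$$c_I=\nu_I(0)=\|\mu_I\|_2^2,\qquad P_I=\{a:\nu_I(a)\ge(1-\delta)c_I\}.$$
Then $c_I\ge1/|\Sigma|$ and $|P_I|c_I\le(1-\delta)^{-1}$. For $j\notin I$ we have $c_{I\cup\{j\}}=(c_I+\nu_I(z_j))/2$.

Start with $I=\emptyset$, and keep adding the least $j\notin I$ with $z_j\notin P_I$. Each addition multiplies $c_I$ by at most $1-\delta/2$, so the process stops with $|I|\le2m^{9/20}$. Repeat the process from scratch on the indices outside $I$, obtaining $I'$. Set $I(z)=I\cup I'$. All remaining entries of $z$ lie in $P_I\cap P_{I'}$. By Cauchy–Schwarz,
$$\rho_*(z)=\|\mu_I*\mu_{I'}\|_\infty\le\sqrt{c_Ic_{I'}}.$$

Call $(I,I',z|_{I\cup I'})$ the *seed* of $z$. There are $\exp(O(m^{3/4}))$ seeds. Each belongs to at most $\min(|P_I|,|P_{I'}|)^\ell$ vectors, so it contributes at most $(1-\delta)^{-\ell}=e^{o(m)}$ to the first sum. This proves the first bound.

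Now fix a seed, and let $M$ be the number of non-spread vectors with this seed. Since $M\le|P_{I'}|^\ell$, they contribute at most $e^{o(m)}(Mc_I^\ell)^{1/2}$. Dropping the subscript $I$, it suffices to show that $Mc^\ell\le e^{-\Omega(m)}$. This is clear if $|P|c\le3/4$, so assume $|P|c>3/4$.

Put $\Lambda=P-P\supseteq P$. We have $\|\mu-\mu(\cdot+a)\|_2^2=2(c-\nu(a))$. The triangle inequality therefore gives $\nu\ge(1-4\delta)c$ on $\Lambda$. Hence
$$|\Lambda|c\le(1-4\delta)^{-1},\qquad |\Lambda|<\tfrac32|P|,\qquad|\Lambda|\le 2|\Sigma|.$$

Freiman's argument shows that $\Lambda$ is a subgroup. If $a=p_1-p_2$ with $p_1,p_2\in P$, then $P-p_1$ and $P-p_2$ both lie in $\Lambda$, so $|P\cap(P+a)|>|P|/2$. Thus for $a,a'\in\Lambda$ the sets $P+a$ and $P+a'$ meet, and $a-a'\in\Lambda$.

If $z_j\notin\Lambda$ for some $j\in I$, then conditioning on all bits except $\epsilon_j$ gives $\nu(\Lambda)\le1/2$. But $\nu(\Lambda)\ge(1-\delta)|P|c>1/2$. So every vector with this seed lies in $\Lambda^\ell$.

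A nonzero character $\chi$ of $\Lambda$ satisfies $\|\chi(a)\|\ge1/4$ for at least a third of the elements $a$. Also, every character of a subgroup extends to $\Lambda$. By Hoeffding's inequality, the proportion of non-spread vectors in $\Lambda^\ell$ is therefore at most $|\Lambda|e^{-\ell/10}$. Consequently
$$Mc^\ell\le2|\Sigma|\,e^{-\ell/10}(1-4\delta)^{-\ell}=e^{-\Omega(m)}.\qquad∎$$

The next lemma treats characteristic zero, all primes and all prime powers at once.

**Lemma 6.** *Let $m/5\le k,\ell\le m$ with $|k-\ell|\le1$, and let $C$ be uniform in $\{0,1\}^{k\times\ell}$. With probability $1-e^{-\Omega(m)}$, the following holds for all abelian groups $\Gamma$ and all endomorphisms $\theta$ of $\Gamma$. If $z\in\Gamma^\ell$ satisfies $C^{\mathsf T}Cz=\theta z$ and $\rho(z)>2^{-r}$, then $z$ is spread.*

Here $\theta$ acts entrywise.

*Proof.* We first reduce to $e^{o(m)}$ groups. Suppose $(\Gamma,\theta,z)$ is a counterexample. Take a maximal family of entries of $z$ with distinct subset sums. Since $\rho(z)>2^{-r}$, it has fewer than $r$ members. Pad it with zeros to get $g_1,\dots,g_r$, and define
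$$\pi:\mathbb Z^r\oplus\mathbb Z^r\to\Gamma,\qquad\pi(a,b)=\sum_i(a_ig_i+b_i\theta g_i).$$
By maximality, $z_j=\pi(a^{(j)},0)$ for some $a^{(j)}\in\{0,\pm1\}^r$.

Call an integer vector *short* if its entries have absolute value at most $m^2$. Let $R$ be the subgroup generated by the short vectors in $\ker\pi$. A maximal linearly independent set of these vectors generates a subgroup of $R$ whose index is bounded by a nonzero maximal minor, and so by $(2rm^2)^{2r}$. Each further generator that enlarges this subgroup at least halves the index. Thus $R$ is generated by $O(r\log m)$ short vectors, and there are only $\exp(O(r^2\log^2m))=e^{o(m)}$ possibilities for $R$.

Work in $\tilde\Gamma=\mathbb Z^{2r}/R$. For $a\in\{0,\pm1\}^r$, define $\tilde\theta[(a,0)]=[(0,a)]$. This is well defined: if $(a-a',0)\in R$, then $(0,a-a')$ is a short vector in $\ker\pi$. The partial map $\tilde\theta$ depends only on $R$.

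Put $\tilde z_j=[(a^{(j)},0)]$ and $\tilde y=C\tilde z$. The equations $C^{\mathsf T}Cz=\theta z$ are short relations, so
$$C\tilde z=\tilde y,\qquad C^{\mathsf T}\tilde y=\tilde\theta\tilde z. \tag{5}$$
The vector $\tilde z$ is not spread, since its homomorphic image $z$ is not. All subset sums of $\tilde y$ and of $\tilde z$ lie in $\Sigma=\{[(a,0)]:a\text{ short}\}$, and $|\Sigma|\le(2m^2+1)^r\le\exp(m^{1/4})$.

Now fix $R$, $\tilde y\in\mathcal Z_k$, and $\tilde z\in\mathcal Z_\ell$ with $\tilde\theta\tilde z$ defined. Let $I=I(\tilde y)$ and $J=I(\tilde z)$ be the sets from Lemma 5. Condition on all entries of $C$ outside the blocks $I^c\times J$ and $I\times J^c$.

In (5), the equation for a row $i\notin I$ now depends only on the entries in $\{i\}\times J$. The equation for a column $j\notin J$ depends only on those in $I\times\{j\}$. These sets of entries are pairwise disjoint. So (5) has probability at most
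$$\rho_*(\tilde z)^{k-|I|}\rho_*(\tilde y)^{\ell-|J|}\le e^{o(m)}\rho_*(\tilde z)^\ell\rho_*(\tilde y)^k,$$
where we used $\rho_*\ge1/|\Sigma|$. Sum over all $\tilde y$ and all non-spread $\tilde z$ using Lemma 5, and then over $R$. ∎

## 4. Large residue fields

By symmetry and a union bound, it suffices to prove Theorem 4 when $v$ corresponds to the last row of $B$. Fix this $v$. A vector $w$ over a field is *isotropic* if $w\cdot w=0$.

**Proposition 7.** *With probability $1-m^{O(1)}/K$, the following statements hold.*

1. *The vectors $A^ke_v$, $0\le k<2m$, form a basis of $\mathbb Q^{2m}$.*
2. *Let $p$ be any prime, and let $\lambda\in\overline{\mathbb F}_p\setminus\{0\}$ satisfy $|\mathbb F_p(\lambda^2)|>K$. Then there is no nonzero isotropic $w$ with $Aw=\lambda w$ and $w_v=0$.*
3. *For every prime $p>K$, neither $B$ nor $B^{\mathsf T}$ has a nonzero isotropic kernel vector over $\mathbb F_p$.*

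*Proof.* **Testing.** Let $C$ be a submatrix of $B$ or $B^{\mathsf T}$ in a fixed position, with dimensions as in Lemma 6. Let $u$ be a further row, restricted to the columns of $C$. A *test vector* is a nonzero vector $z$ over a field such that $C^{\mathsf T}Cz=\theta z$, where the subring generated by $1$ and $\theta$ has more than $K$ elements.

The group $\langle z\rangle$ is closed under multiplication by $\theta$, so it has more than $K$ elements. On the event of Lemma 6, (4) then gives $\rho(z)\le2/K$. Suppose we select $m^{O(1)}$ test vectors, over any fields, as a function of $C$. Since $u$ is independent of $C$, with probability $1-m^{O(1)}/K$ none is orthogonal to $u$.

We make such selections for $O(m)$ submatrices below, and assume that all the tests succeed. By [12], we may also assume that the leading $j\times j$ submatrix $B_j$ of $B$ is nonsingular for $\lfloor m/3\rfloor\le j\le m$.

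**Adding one vertex.** Number the vertices $1,\dots,2m$, alternating between the sides, with $v=2m$. Let $A_j$ be the adjacency matrix on the first $j$ vertices. Let $u_j\in\{0,1\}^j$ record their adjacencies to vertex $j+1$. For a scalar $\lambda$, write $E_j=\ker(\lambda I-A_j)$. Over any field:

- **(a)** The vectors of $E_{j+1}$ with last entry zero are exactly the $(w,0)$ with $w\in E_j\cap u_j^\perp$.
- **(b)** If $u_j$ is not orthogonal to $E_j$, then $\dim E_{j+1}=\dim E_j-1$.

Statement (a) is immediate. For (b), if $(w,c)\in E_{j+1}$, then $cu_j=(\lambda I-A_j)w$ is orthogonal to $E_j$. So $c=0$, and (a) applies.

If $\lambda\ne0$ and $0\neq w\in E_j$, the restriction $z$ of $w$ to the side opposite $j+1$ is nonzero. It satisfies $C^{\mathsf T}Cz=\lambda^2z$ for the corresponding block $C$ of $A_j$. So for $j\ge\lfloor m/2\rfloor$ we may test $w$ against $u_j$, provided the characteristic is zero or $|\mathbb F_p(\lambda^2)|>K$.

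**Proof of 1.** For $\lfloor m/2\rfloor\le j<2m$, test one real eigenvector for each nonzero eigenvalue of $A_j$. Suppose $\lambda\ne0$ and $\dim E_j\ge2$ for some $j\ge m$. Then $E_{j-1}\ne0$ by (a), so $\dim E_{j-1}=\dim E_j+1$ by (b). Iterating down to $h=\lfloor m/2\rfloor$ gives $\dim E_h\ge2+j-h>h$, which is impossible.

Thus the nonzero real eigenvalues of $A_j$ are simple for $m\le j\le2m$. As $B$ is nonsingular, $A$ has simple spectrum. By (a) and the tests at $j=2m-1$, no eigenvector of $A$ vanishes at $v$. This proves 1.

**Proof of 2.** For $m\le j<2m$, write $\det(xI-A_j)=x^{a_j}g_j(x)$ with $g_j(0)\ne0$. We have just shown that $g_j$ has nonzero discriminant, a property that depends only on $A_j$. This discriminant has absolute value at most $(4m)^{4m^2}$. Hence there are only $m^{O(1)}$ pairs $(p,\lambda)$ with $\lambda\in\overline{\mathbb F}_p$ a nonzero multiple root of $\det(xI-A_j)$.

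For each such pair with $|\mathbb F_p(\lambda^2)|>K$, test one nonzero vector in $E_j$. If $E_j$ contains at most two isotropic lines, also test a nonzero vector on each of them.

Note that $\lambda$ is a multiple root whenever $E_j$ contains a nonzero isotropic vector $w$. This is clear if $\dim E_j\ge2$. Otherwise $w\in E_j^\perp=\operatorname{im}(\lambda I-A_j)$, which gives a nontrivial Jordan block.

Suppose that 2 fails. By (a), $E_{2m-1}$ contains a nonzero isotropic vector orthogonal to $u_{2m-1}$. Because the tests succeed, $E_{2m-1}$ has more than two isotropic lines. So either it has dimension at least three, or it is a plane consisting of isotropic vectors.

By (a), $E_{2m-2}$ then has dimension at least two or contains a nonzero isotropic vector. Thus $\lambda$ was tested at $j=2m-2$, and (b) gives $\dim E_{2m-2}\ge3$. Iterating (a) and (b) gives $\dim E_j\ge2m+1-j$ down to $j=m$, which is impossible.

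**Proof of 3.** By symmetry it suffices to treat $B$. For $\lfloor m/3\rfloor\le j<m$, the nonzero integer $\det B_j$ has $m^{O(1)}$ prime divisors. For each such prime $p>K$, test a right kernel vector of $B_j$ against the next row, and a left kernel vector against the next column.

Fix $p>K$, and let $c_j$ be the corank of $B_j$ modulo $p$. If $c_j\ge1$, the tests show that the new row and column raise the rank by two, so $c_{j+1}=c_j-1$. In all cases $c_j\ge c_{j+1}-1$. Thus $c_{m-1}\ge2$ would imply $c_j\ge m+1-j$ down to $j=\lfloor m/3\rfloor$, which is impossible. So $c_{m-1}\le1$. Using the last column test if $c_{m-1}=1$, we see that the first $m-1$ rows of $B$ are independent modulo $p$.

Their common kernel modulo $p$ is spanned by the integer vector $z^0$ of signed maximal minors. Since $0<z^0\cdot z^0\le m\cdot m!^2$, only $m^{O(1)}$ primes divide $z^0\cdot z^0$. For each such $p>K$ with $z^0\not\equiv0\pmod p$, test $z^0$ modulo $p$ against the last row. This proves 3. ∎

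## 5. Invariant subgroups of moderate order

Call a finite subgroup of $\mathbb T^m$ *isotropic* if it is the image of a subgroup of $\mathbb Q^m$ on which the dot product takes integer values. Call it *wide* if all its nonzero elements are wide.

A finite group $N=N_1\oplus N_2\subseteq\mathbb T^m\oplus\mathbb T^m$ is *admissible* if:

- $N_1$ and $N_2$ are isotropic;
- the last coordinate vanishes on $N_1$;
- $BN_2\subseteq N_1$ and $B^{\mathsf T}N_1\subseteq N_2$.

**Proposition 8.** *With probability $1-O(K^{-1/4})$, every admissible $N$ with $|N|<2^r$ has $N_1,N_2$ wide and satisfies $|N|<K$.*

The proof is a first moment calculation based on two lemmas.

**Lemma 9.** *Let $N_1,N_2\subseteq\mathbb T^m$ be fixed wide subgroups of order at most $2^r$, and put $h=|\operatorname{Hom}(N_1,N_2)|$. Then*
$$\Pr(BN_2\subseteq N_1,\ B^{\mathsf T}N_1\subseteq N_2)\le\frac{2h^3}{(|N_1||N_2|)^m}.$$

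*Proof.* Let $\mathcal U$ be the group of $m\times m$ matrices over $\mathbb T$ with rows in $N_2$. Let $\mathcal V$ be the group of those with columns in $N_1$. A matrix in $\mathcal U\cap\mathcal V$ is determined by the homomorphism it induces from $\mathbb Z^m/N_2^\perp\cong N_2$ to $N_1$, where $N_2^\perp$ is the annihilator of $N_2$. So $|\mathcal U\cap\mathcal V|\le h$.

There are $h^2$ choices for the maps $N_2\to N_1$ and $N_1\to N_2$ induced by $B$ and $B^{\mathsf T}$. Each choice prescribes the character of $N_2$ given by each row of $B$, and the character of $N_1$ given by each column. By orthogonality of characters, the probability of a given choice is at most
$$\frac1{|\mathcal U||\mathcal V|}\sum_{U\in\mathcal U,\,V\in\mathcal V}\prod_{i,j}|\cos\pi(U+V)_{ij}|\le\frac{h}{(|N_1||N_2|)^m}\sum_{Y\in\mathcal U+\mathcal V}e^{-\|Y\|^2}.$$
We show that the last sum is $1+o(1)$. Its terms with $\|Y\|^2>2rm$ contribute at most $2^{2rm}e^{-2rm}=o(1)$.

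Let $Y=U+V$ satisfy $\|Y\|^2\le2rm$. Call an index $i$ *good* if the row $Y_i$ satisfies $\|Y_i\|^2\le40r$. All but at most $m/20$ indices are good. Let $\gamma_i\in\widehat N_1=\operatorname{Hom}(N_1,\mathbb T)$ be the $i$th coordinate function.

Every element of $\widehat N_1$ is a sum of at most $100r$ terms $\gamma_i$ with $i$ good. To see this, take the random walk whose step is $0$ with probability $1/2$, and otherwise $\gamma_i$ for a uniformly random good $i$. Since $N_1$ is wide, the nontrivial Fourier coefficients of a step have modulus at most $1-(1-2^{-1/2})/20<0.99$. As $2^r(0.99)^{100r}<1$, every element has positive probability after $100r$ steps.

Evaluation on the columns of $V$ defines a homomorphism $\psi:\widehat N_1\to\mathbb T^m/N_2$ with $\psi(\gamma_i)=Y_i+N_2$. By the preceding paragraph, each $\psi(\gamma)$ has a representative $\sigma(\gamma)\in\mathbb T^m$ with
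$$\|\sigma(\gamma)\|\le\tau:=100r\sqrt{40r}=o(\sqrt m).$$
The element $\sigma(\gamma+\gamma')-\sigma(\gamma)-\sigma(\gamma')$ lies in $N_2$ and has norm at most $3\tau$. It is zero because $N_2$ is wide. So $\sigma$ is a homomorphism.

Let $V'$ have rows $\sigma(\gamma_i)$. Each coordinate of $\sigma$ is evaluation at an element of $N_1$, so $V'\in\mathcal V$. Also $U'=Y-V'\in\mathcal U$. Let $a$ be the number of nonzero rows of $U'$, and $b$ the number of nonzero columns of $V'$.

We have $bm/160\le\|V'\|^2\le m\tau^2$, so $b\le m/20$. Each nonzero row of $U'$ therefore contributes at least $m/320$ to $\|Y\|^2$ from entries outside these $b$ columns. Hence $a\le640r\le m/20$. In turn, each nonzero column of $V'$ contributes at least $m/320$ from entries outside those $a$ rows. Thus
$$\|Y\|^2\ge(a+b)m/320.$$
There are at most $(m2^r)^{a+b}$ pairs $(U',V')$ with given $a,b$. So these $Y$ contribute at most
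$$\sum_{a,b\ge0}(m2^re^{-m/320})^{a+b}=1+o(1).\qquad∎$$

For a finite abelian group $\Gamma=\bigoplus_i\mathbb Z/d_i$ with all $d_i\ge2$, put
$$\kappa(\Gamma)=\prod_{i\le j}\gcd(d_i,d_j)=\sqrt{|\Gamma|\,|\operatorname{End}\Gamma|}.$$

**Lemma 10.** *Let $|\Gamma|\le2^r$ and $\ell\in\{m-1,m\}$. The number of isotropic subgroups of $\mathbb T^m$ isomorphic to $\Gamma$ and supported on the first $\ell$ coordinates is at most*
$$\frac{2|\Gamma|^\ell}{\kappa(\Gamma)\,|\operatorname{Aut}\Gamma|}.$$

*Proof.* A homomorphism $\Gamma\to\mathbb T^\ell$ sends the $i$th generator to $x_i/d_i$ with $x_i\in(\mathbb Z/d_i)^\ell$. Isotropy requires $x_i\cdot x_j\equiv0\pmod{\gcd(d_i,d_j)}$ for all $i\le j$. For a uniformly random homomorphism, these congruences hold with probability
$$\frac1{\kappa(\Gamma)}\sum_{c}\Big(\mathbb E_{t\in\Gamma}\,e^{2\pi\mathrm i\,q_c(t)}\Big)^\ell,\qquad q_c(t)=\sum_{i\le j}\frac{c_{ij}t_it_j}{\gcd(d_i,d_j)}\in\mathbb T,$$
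where $c_{ij}$ runs modulo $\gcd(d_i,d_j)$.

Let $c\ne0$, so that $q_c$ is not identically zero. If $q_c$ is additive, the expectation vanishes. Otherwise the bilinear form $q_c(t+t')-q_c(t)-q_c(t')$ has radical of index at least two. Expanding the squared modulus of the expectation then bounds that square by $1/2$.

The probability is thus at most $\kappa(\Gamma)^{-1}+2^{-\ell/2}\le2/\kappa(\Gamma)$, since $\kappa(\Gamma)\le2^{r^2}$. Finally, each subgroup being counted is the image of $|\operatorname{Aut}\Gamma|$ embeddings. ∎

*Proof of Proposition 8.* Assume the conclusion of Lemma 6 for $B$ and $B^{\mathsf T}$. Let $N$ be admissible with $|N|<2^r$.

The coordinate functions $z_1,\dots,z_m$ generate $\widehat N_2$. They satisfy $B^{\mathsf T}Bz=\theta z$, where $\theta$ is dual to the action of $B^{\mathsf T}B$ on $N_2$. Since $\rho(z)\ge1/|N_2|>2^{-r}$, the vector $z$ is spread. By duality, this says that $N_2$ is wide. The same argument applies to $N_1$.

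By Lemmas 9 and 10, the expected number of admissible groups with $N_i$ wide and $N_i\cong\Gamma_i$, where $|\Gamma_i|\le 2^r$, is at most $8w(\Gamma_1,\Gamma_2)$. Here
$$w(\Gamma_1,\Gamma_2)=\frac{|\operatorname{Hom}(\Gamma_1,\Gamma_2)|^3}{|\Gamma_1|\,\kappa(\Gamma_1)\kappa(\Gamma_2)\,|\operatorname{Aut}\Gamma_1|\,|\operatorname{Aut}\Gamma_2|}.$$
By Markov's inequality it suffices to prove
$$\sum_{\Gamma_1,\Gamma_2}w(\Gamma_1,\Gamma_2)\,(|\Gamma_1||\Gamma_2|)^{1/4}<\infty, \tag{6}$$
where the sum is over all pairs of isomorphism classes of finite abelian groups.

This sum is an Euler product. Let $\Gamma_1,\Gamma_2$ be $p$-groups with $|\Gamma_1||\Gamma_2|=p^s$, where $s\ge1$. Let $a_k$ and $b_k$ be their numbers of cyclic factors of order at least $p^k$. Then
$$|\operatorname{Hom}(\Gamma_1,\Gamma_2)|=p^{\sum a_kb_k},\qquad\kappa(\Gamma_1)=p^{\sum a_k(a_k+1)/2}.$$
The standard formula for the number of automorphisms gives
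$$|\operatorname{Aut}\Gamma_1|=p^{\sum a_k^2}\prod_k\prod_{i=1}^{a_k-a_{k+1}}(1-p^{-i})\ge4^{-\sqrt{2s}}\,p^{\sum a_k^2},$$
because each inner product exceeds $1/4$ and at most $\sqrt{2s}$ of them are nonempty. The same formulas hold for $\Gamma_2$. Hence $w\le16^{\sqrt{2s}}p^{-E}$, where
$$E=\sum_k\Big(\tfrac32(a_k-b_k)^2+\tfrac32a_k+\tfrac12b_k\Big)\ge s+\sum_k(a_k-b_k)^2\ge\max(s,2).$$

There are $e^{O(\sqrt s)}$ pairs of partitions of total size $s$. So the Euler factor at $p$ is at most
$$1+\sum_{s\ge1}e^{O(\sqrt s)}p^{s/4-\max(s,2)}=1+O(p^{-3/2}).$$
This proves (6). ∎

## 6. Proof of Theorem 4

Assume the conclusions of Propositions 7 and 8. They hold with probability $1-\exp(-\Omega(m^{1/10}))$. Let $(G',v')$ be as in the theorem, with adjacency matrix $A'$.

**A rational orthogonal matrix.** Since $\phi_{G-v}/\phi_G=\sum_k(A^k)_{vv}x^{-k-1}$, we have $(A^k)_{vv}=(A'^k)_{v'v'}$ for all $k$. So the matrices
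$$W=[e_v,Ae_v,\dots,A^{2m-1}e_v],\qquad W'=[e_{v'},A'e_{v'},\dots,A'^{2m-1}e_{v'}]$$
satisfy $W^{\mathsf T}W=W'^{\mathsf T}W'$. Both are invertible by Proposition 7(1). Thus $Q=WW'^{-1}$ is rational and orthogonal, and $Qe_{v'}=e_v$. The Cayley–Hamilton theorem gives $AQ=QA'$.

The graph $G'$ is bipartite, since its spectrum is symmetric. Fix a bipartition with $v'$ on the first side. The columns of $W'$ are independent and are supported alternately on the two sides, as are those of $W$. Hence both sides of $G'$ have $m$ vertices, and $Q=Q_1\oplus Q_2$. If $B'$ is the off-diagonal block of $A'$, then
$$BQ_2=Q_1B',\qquad B^{\mathsf T}Q_1=Q_2B'^{\mathsf T}.$$

Let $N_i\subseteq\mathbb T^m$ be generated by the columns of $Q_i$. Then $N=N_1\oplus N_2$ is admissible. Isotropy follows from orthogonality, and invariance from the displayed equations. The $v$-coordinate vanishes because row $v$ of $Q$ is $e_{v'}^{\mathsf T}$.

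**The composition factors of $N$ are small.** Regard $N$ as a $\mathbb Z[t]$-module with $t$ acting as $A^2$. Let $\mathbb Z[t]/\mathfrak m$ be a composition factor, where $\mathfrak m=(p,f)$ and $f$ is monic and irreducible modulo $p$. We claim that it has order at most $K$.

A finite module is the direct sum of its primary components, so the submodule $N[\mathfrak m]$ annihilated by $\mathfrak m$ is nonzero. Identify $p^{-1}\mathbb Z^{2m}/\mathbb Z^{2m}$ with $\mathbb F_p^{2m}$. Then $N[\mathfrak m]=N_1[\mathfrak m]\oplus N_2[\mathfrak m]$ is an $A$-invariant subspace on which the dot product and the $v$-coordinate vanish.

If $f\equiv t\pmod p$, take a nonzero $w\in N[\mathfrak m]$ supported on one side. Either $w$ or $Aw$ gives a nonzero isotropic kernel vector of $B$ or $B^{\mathsf T}$. So $p\le K$ by Proposition 7(3).

Otherwise $N[\mathfrak m]\otimes\overline{\mathbb F}_p$ contains an eigenvector of $A$, whose eigenvalue $\lambda$ is nonzero and satisfies $f(\lambda^2)=0$. This eigenvector is isotropic and vanishes at $v$. So $|\mathbb Z[t]/\mathfrak m|=|\mathbb F_p(\lambda^2)|\le K$ by Proposition 7(2). The claim follows.

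**The group $N$ is small.** Let $M=M_1\oplus M_2$ be a proper admissible subgroup of $N$. Choose a simple $\mathbb Z[t]$-submodule $D$ of $N_1/M_1$ or of $N_2/M_2$. The preimage of $D+AD$ in $N$ is admissible, strictly contains $M$, and has order at most $K^2|M|$.

If $|N|\ge K$, repeating this from $M=0$ produces an admissible group whose order lies in $[K,K^3)=[K,2^r)$. This contradicts Proposition 8. Hence $|N|<K$, and the same proposition shows that $N_1$ and $N_2$ are wide.

**Conclusion.** Each column of $Q_i$ is a unit vector, so its image $\xi\in N_i$ satisfies $\|\xi\|^2\le1<m/160$. Since $N_i$ is wide, $\xi=0$. Thus $Q$ is integral and orthogonal, so it is a signed permutation matrix. Taking entrywise absolute values in $A=QA'Q^{\mathsf T}$ gives an isomorphism from $G'$ to $G$ that sends $v'$ to $v$.

This proves Theorem 4, and with it Theorems 2 and 1. ∎
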